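\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand\CC{{\mathbb C}}
\newcommand\RR{{\mathbb R}}
\newcommand\lieg{{\mathfrak g}}
\newcommand\liek{{\mathfrak k}}
\newcommand\liep{{\mathfrak p}}
\newcommand\liea{{\mathfrak a}}
\newcommand\eps{\varepsilon}
\newcommand\dv{\operatorname{div}}
\newcommand\tr{\operatorname{tr}}
\newcommand\gr{\operatorname{gr}}
\newcommand\AV{\operatorname{AV}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\scal{\operatorname{scal}}
\newcommand\rank{\operatorname{rank}}
\newcommand\Ext{\operatorname{Ext}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Spectral isolation in nonpositive curvature]{SPECTRAL ISOLATION OF THE LOCALLY SYMMETRIC SPACES OF NONPOSITIVE CURVATURE}
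\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that every closed locally symmetric space $(M,g_0)$ of nonpositive curvature, of any rank, is spectrally isolated: a Riemannian metric close to $g_0$ with the same Laplace spectrum is isometric to $g_0$. To a sequence of counterexamples we attach, by means of the heat invariants, a nonzero divergence free symmetric tensor $h$. The wave trace, read at frequencies near the inverse of the size of the perturbation, shows that $h$ has integral zero on every closed geodesic. Then we split $h$ into vector valued functions $F$, one for each irreducible constituent of $L^2(\Gamma\backslash G)$. These solve two invariant systems, of orders two and one, and representation theory tells us where such simultaneous solutions can occur. Finally we deduce that $h=0$. Along the way we determine the kernel of the X-ray transform on the symmetric $2$-tensors of $M$.
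\end{abstract}

\maketitle

\section{Introduction}

The spectrum of the Laplacian on functions does not determine a closed Riemannian manifold. There are isospectral locally symmetric spaces which are not isometric, both in rank one \cite{Vi} and in higher rank \cite{Sp}, and there are continuous families of isospectral metrics \cite{GW}. A metric $g_0$ is called \emph{spectrally isolated}, or locally audible, if it has a $C^\infty$ neighborhood in which every metric with the same spectrum, counted with multiplicities, is isometric to $g_0$. Metrics with a distinguished geometry are expected to have this property, see the introductions of \cite{GSS} and \cite{LR}.

Spectral isolation was proved in 1980 by Kuwabara \cite{Ku} for flat manifolds and by Tanno \cite{Ta} for round spheres. In negative curvature, Guillemin and Kazhdan \cite{GK} and later Croke and Sharafutdinov \cite{CS} ruled out isospectral deformations by studying the integrals of a symmetric tensor over the closed geodesics. Sharafutdinov \cite{Sh} combined this with the heat invariants and obtained the isolation of hyperbolic metrics. We regard the whole negatively curved locally symmetric case as due to him. The later results that we know either need an Anosov geodesic flow, like the local rigidity of the marked length spectrum \cite{GL}, or restrict the competing metrics to be homogeneous \cite{GSS, LR} or locally symmetric \cite{PS}.

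This leaves open the compact quotients of the symmetric spaces of noncompact type and higher rank, such as $\mathrm{SL}(3,\RR)/\mathrm{SO}(3)$ or $H^2\times H^2$. As far as we know, not even isospectral deformations had been excluded for them. Here the flow is not Anosov. The closed geodesics come in families of various dimensions, which break up under perturbation, and a large family may hide a smaller one of the same length in the wave trace. Besides, nonpositive curvature is lost: on an irreducible quotient of higher rank every metric of nonpositive curvature is locally symmetric \cite{BGS}.

In the present paper we solve the problem in every rank. We prove that \emph{every closed locally symmetric space of nonpositive curvature is spectrally isolated among all Riemannian metrics} (Theorem \ref{main}). The space may be reducible, its factors may be scaled arbitrarily, and a Euclidean factor is allowed.

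The algebraic part bears some resemblance to the work of Pacharoni, Tirao and Zurri\'an \cite{PTZ} on the matrix valued spherical functions of the three dimensional sphere. They encode such a function in a vector valued one, which solves an invariant system of order two and another of order one. They uncouple the first system after restricting to the abelian factor of $G=KAK$, and they identify the simultaneous solutions by the representation theory of $G$. We work with the $K$-module of symmetric $2$-tensors. Our systems are different, and in arbitrary rank we use a computation of symbols rather than explicit hypergeometric solutions.

Several ideas are borrowed. Deriving a differential equation from flat tori goes back to Michel and to Gasqui and Goldschmidt, who worked in compact type, see \cite{GG}. The appeal to a vanishing theorem for $H^1$ is in the spirit of the local rigidity of Calabi and Weil. The use of the heat invariants to produce a limit tensor is modeled on \cite{Ku, Sh}. The trace formula for families of closed geodesics is that of \cite{DG, DKV}.

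The paper is organized as follows. Section \ref{prelim} collects the known results that we use. In Section \ref{operators} we introduce the two operators $D$ and $E$, and in Section \ref{simult} we show that very few representations carry a simultaneous solution. In Section \ref{Ftoh} we deduce that a symmetric $2$-tensor with integral zero on all closed geodesics is a Lie derivative of the metric, see Theorem \ref{xray}. This extends to higher rank the theorem of \cite{CS} for these tensors. In Section \ref{sequence} we construct such a tensor from a sequence of isospectral metrics. The families of different dimensions are separated in Proposition \ref{separate}. The main theorem is proved in Section \ref{isolation}, and the Appendix contains a stationary phase computation.

\section{Preliminaries}\label{prelim}

\subsection{The groups $G$, $K$ and $\Gamma$}
\

Throughout, $(M,g_0)$ is a closed connected locally symmetric space of dimension $n\ge2$ and nonpositive sectional curvature. Its universal cover is
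$$X=X_0\times X_1\times\dots\times X_s,$$
where $X_0=\RR^\ell$ and $X_1,\dots,X_s$ are irreducible symmetric spaces of noncompact type. Let $G_0$ be the group of translations of $X_0$. For $j\ge1$ let $G_j$ be the identity component of the isometry group of $X_j$, which is a noncompact simple Lie group with trivial center. We put $G'=G_1\times\dots\times G_s$ and $G=G_0\times G'$.

The stabilizer $K\subset G$ of a point $o\in X$ is compact and connected. We have the Cartan decomposition $\lieg=\liek\oplus\liep$, with
$$T_oX=\liep=\liep_0\oplus\liep_1\oplus\dots\oplus\liep_s.$$
For $j\ge1$ the group $K\cap G_j$ acts irreducibly and nontrivially on the real vector space $\liep_j$. We fix a maximal abelian subspace $\liea\subset\liep$. Every abelian subspace of $\liep$ is $K$-conjugate to a subspace of $\liea$. By a \emph{flat} we mean a submanifold $u\exp(\liea)o$ with $u\in G$.

\begin{lem}\label{cover}
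The manifold $M$ has a finite cover $\Gamma\backslash X$, with $\Gamma\subset G$, which has the following properties.
\begin{enumerate}
\item[i)] $L=\Gamma\cap G_0$ is a lattice in $G_0$.
\item[ii)] For a dense set of $u\in G$ the flat $u\exp(\liea)o$ is periodic, that is, its stabilizer in $\Gamma$ acts cocompactly on it.
\item[iii)] For $j\ge1$, the projection $\Gamma_j$ of $\Gamma$ to $G_j$ is either dense or a torsion free cocompact lattice. In the second case every element of $\Gamma_j$ has a positive power which is the projection of an element of $\Gamma\cap(G_0\times G_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Eberlein's theorem \cite{Eb}, the translations of $X_0$ contained in $\pi_1(M)$ form a lattice in $G_0$. This lattice is normal in $\pi_1(M)$, so the linear parts of $\pi_1(M)$ on $X_0$ form a finite group. Hence $\Gamma=\pi_1(M)\cap G$ has finite index and satisfies i), and its projection $\Gamma'$ to $G'$ is a cocompact lattice. Property ii) follows from i) and from Mostow's theorem that the periodic flats of a cocompact lattice of $G'$ are dense (see \S8 in \cite{Mo}).

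For iii) we use the Borel density theorem and its consequences (see Chapter V in \cite{Ra}). The Lie algebra of the closure of $\Gamma_j$ is an ideal, so $\Gamma_j$ is dense or discrete. If it is discrete, then it is cocompact, and the kernel of $\Gamma'\to\Gamma_j$ is a cocompact lattice in the product of the other simple factors. Such a lattice has finite index in its normalizer. Therefore $\Gamma'\cap G_j$ has finite index in $\Gamma_j$. By Selberg's lemma the discrete groups $\Gamma_j$ become torsion free when we pass to a suitable subgroup of finite index of $\Gamma$, and this preserves the other properties.
\end{proof}

\subsection{Symmetric tensors and spherical functions}
\

Let $(\pi,V)$ be a unitary representation of $G$. We write $xv$ for the action of $x\in\lieg$ on a smooth vector $v$.

\begin{definition}
A \emph{form of type $\pi$} is a symmetric bilinear map $F$ from $\liep\times\liep$ to the smooth vectors of $V$ such that $F(kx,ky)=\pi(k)F(x,y)$ for all $k\in K$.
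\end{definition}

If $\pi$ is irreducible, $F$ takes values in the irreducible $(\lieg,K)$-module $V_K$ of $K$-finite vectors. Viewing $F$ as a linear map on $S^2\liep_\CC$, we get the matrix valued spherical function $\Phi(u)=F^*\pi(u)F$. It will be more convenient to work with $F$ than with $\Phi$.

A smooth symmetric $2$-tensor $h$ on $\Gamma\backslash X$ defines a form for the right regular representation on $L^2(\Gamma\backslash G)$, namely
\begin{equation}\label{hF}
F(x,y)(\Gamma u)=h_{uo}(u_*x,u_*y).
\end{equation}
For $z\in\liep$ the transvections $\exp tz$ realize parallel transport. Thus $zF(x,y)$ corresponds to $(\nabla_zh)(x,y)$.

The space $L^2(\Gamma\backslash G)$ is a Hilbert sum of irreducible representations. Each one is of the form $\pi=\chi\otimes\pi_1\otimes\dots\otimes\pi_s$, where $\chi$ is a character of $G_0$ and $\pi_j$ is either trivial or infinite dimensional. We define
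$$r(\pi)=\sum_{j\ge1,\ \pi_j\text{ nontrivial}}\rank X_j .$$

\begin{prop}\label{vanishing}
If $\pi$ is irreducible and $r(\pi)\ge2$, then $\Ext^1_{(\lieg,K)}(W,V_K)=0$ for every finite dimensional $(\lieg,K)$-module $W$.
\end{prop}

\begin{proof}
We may assume that $W$ is irreducible, so that $W^*=W_0\otimes\dots\otimes W_s$. The group in question is $H^1(\lieg,K;V_K\otimes W^*)$. The theorem of Borel--Wallach and Zuckerman (\S V.3 in \cite{BW}, and \cite{Zu}) says that if $\pi_j$ is irreducible, unitary and nontrivial, then the relative Lie algebra cohomology of $\pi_j\otimes W_j$ vanishes in the degrees less than $\rank X_j$. Now we apply the K\"unneth formula.
\end{proof}

\subsection{Associated varieties}\label{AV}
\

A finitely generated $(\lieg,K)$-module $W$ has good $K$-stable filtrations, and $\gr W$ is then a finitely generated $S(\liep_\CC)$-module. Its support $\AV(W)\subset\liep_\CC^*$ does not depend on the filtration. Good filtrations induce good filtrations on submodules, quotients and exterior tensor products. Hence $\AV$ can only decrease when we pass to a subquotient, and the variety of an exterior tensor product is the product of the varieties. Moreover, $\AV(W)\subset\{0\}$ if and only if $\dim W<\infty$. For these facts see \cite{Vo}.

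\subsection{Tensors of zero energy}
\

A smooth symmetric tensor $h$ has \emph{zero energy} if $\int h(\dot c,\dots,\dot c)\,dt=0$ over every closed geodesic $c$. The Lie derivatives $\mathcal L_Yg_0$ have zero energy. Every smooth symmetric $2$-tensor is the $L^2$-orthogonal sum of a Lie derivative and a divergence free tensor.

\begin{thm}[\cite{CS}]\label{CS}
On a closed manifold of negative sectional curvature, a $1$-form of zero energy is exact, and a symmetric $2$-tensor of zero energy is a Lie derivative of the metric.
\end{thm}

\section{The differential operators $D$ and $E$}\label{operators}

Let $\{e_a\}$ be an orthonormal basis of $\liep$. For a form $F$ of any type we define
\begin{align*}
(DF)(\xi,\eta)&=\eta^2F(\xi,\xi)-2\,\xi\eta F(\xi,\eta)+\xi^2F(\eta,\eta), && \xi,\eta\in\liep,\ [\xi,\eta]=0,\\
(EF)(y)&=\textstyle\sum_a e_aF(e_a,y), && y\in\liep.
\end{align*}
Under \eqref{hF} the operator $E$ is the divergence. Up to a constant, $D$ is the linearized curvature of the metric induced on the flats.

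\subsection{Reduction to a flat}
\

On a periodic flat the system $DF=0$ has constant coefficients, and it is uncoupled by Fourier series.

\begin{prop}\label{flat}
Let $h$ be a symmetric $2$-tensor of zero energy on $\Gamma\backslash X$, and let $F$ be given by \eqref{hF}. Then $DF=0$. If moreover the lift of $h$ to $X$ is $G$-invariant, then $h=0$.
\end{prop}

\begin{proof}
Let $u\exp(\liea)o$ be a periodic flat, which we identify with $\liea$. By Bieberbach's theorem its stabilizer induces on it a lattice $\Lambda$ of translations. Hence, for $\xi,\eta,H\in\liea$,
$$F(\xi,\eta)(\Gamma u\exp H)=\sum_{\nu\in\Lambda^*}h_\nu(\xi,\eta)\,e^{2\pi i\nu(H)}.$$
If $0\ne\xi\in\Lambda$, the segment $H+t\xi$, $0\le t\le1$, projects to a closed geodesic. Thus
$$\sum_{\nu(\xi)=0}h_\nu(\xi,\xi)\,e^{2\pi i\nu(H)}=0\qquad\text{for all }H\in\liea .$$
Since $\Lambda\cap\ker\nu$ is a lattice in $\ker\nu$, the quadratic form $h_\nu$ vanishes on $\ker\nu$.

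The $\nu$-th Fourier coefficient of $(DF)(\xi,\eta)$ is $-4\pi^2h_\nu(\theta,\theta)$, where $\theta=\nu(\eta)\xi-\nu(\xi)\eta$ lies in $\ker\nu$. Therefore $(DF)(\xi,\eta)$ vanishes at $\Gamma u$, and by Lemma \ref{cover} ii) it vanishes everywhere. By $K$-equivariance the same holds for all commuting pairs.

We have also seen that $h_0=0$. If $h$ is $G$-invariant, this says that the $K$-invariant quadratic form $h_o$ vanishes on $\liea$, hence on $\liep$.
\end{proof}

\subsection{The symbol of $D$}
\

We identify $\liep_{j,\CC}^*$ with the space of linear forms on $\liep_\CC$ which vanish on the other summands. Let $Z\subset\liep_\CC^*$ be the union of $\{0\}$ and of those $\liep_{j,\CC}^*$ for which $j\ge1$ and $\rank X_j=1$.

\begin{lem}\label{symbol}
Let $\zeta\in\liep_\CC^*\setminus Z$, and let $q$ be a quadratic form on $\liep_\CC$ such that
\begin{equation}\label{q}
q\big(\zeta(\eta)\xi-\zeta(\xi)\eta\big)=0
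\end{equation}
for all commuting $\xi,\eta\in\liep$. Then $q$ is divisible by $\zeta$.
\end{lem}

\begin{proof}
Since $K$ is Zariski dense in its complexification $K_\CC$, equation \eqref{q} holds for all $\xi,\eta\in k\liea_\CC$ and all $k\in K_\CC$.

We claim that for some $k\in K_\CC$ the form $(\zeta\circ k)|_{\liea_\CC}$ is nonzero and is not proportional to any restricted root. This is clear if $s=0$. Suppose that $s\ge1$ and that the claim fails. Then the irreducible variety $K_\CC$ is the union, over the roots $\alpha$, of the closed sets $\{k:\zeta(k\ker\alpha)=0\}$. So there is a root $\alpha$, say of $X_j$, such that $\zeta$ vanishes on the span of $K\ker\alpha$. This span contains $\liep_i$ for all $i\ne j$, and it also contains $\liep_j$ if $\rank X_j\ge2$. Thus $\zeta\in Z$, which is a contradiction.

Replacing $\zeta$ and $q$ by $\zeta\circ k$ and $q\circ k$, we may assume that $k=e$. The hyperplane $\liea_\CC\cap\ker\zeta$ of $\liea_\CC$ is not the kernel of a root, so it contains a regular element $\xi_0$. The action map $K_\CC\times\liea_\CC\to\liep_\CC$ is a submersion at $(e,\xi_0)$. Hence each $\xi\in\ker\zeta$ near $\xi_0$ lies in some $k\liea_\CC$ with $k$ near $e$, and this space contains a vector $\eta$ with $\zeta(\eta)=1$. Now \eqref{q} gives $q(\xi)=0$. Thus $q$ vanishes on an open subset of $\ker\zeta$, and the lemma follows.
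\end{proof}

\section{Simultaneous solutions of $D$ and $E$}\label{simult}

For a finite dimensional $K$-module $U$ we put $P(U)=\mathcal U(\lieg_\CC)\otimes_{\mathcal U(\liek_\CC)}U$. With the filtration by degree we have $\gr P(U)=S(\liep_\CC)\otimes U$. The $(\lieg,K)$-maps from $P(U)$ to a module are the same as the $K$-maps from $U$ to that module. Let us consider
$$\partial:P(S^2\liep_\CC)\longrightarrow P(\liep_\CC),\qquad \partial(1\otimes xy)=\tfrac12(x\otimes y+y\otimes x).$$
Let $N\subset P(S^2\liep_\CC)$ be the submodule generated by the elements
\begin{equation}\label{rel}
\eta^2\otimes\xi^2-2\,\xi\eta\otimes\xi\eta+\xi^2\otimes\eta^2,\qquad \xi,\eta\in\liep,\ [\xi,\eta]=0.
\end{equation}
The image of \eqref{rel} under $\partial$ is $\eta^2\xi\otimes\xi-\xi\eta(\xi\otimes\eta+\eta\otimes\xi)+\xi^2\eta\otimes\eta=0$. Hence $N\subset\ker\partial$.

\begin{prop}\label{homology}
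The cokernel of $\partial$ is finite dimensional, and we have $\AV(\ker\partial/N)\subset Z$.
\end{prop}

\begin{proof}
The fiber of $\gr\partial$ at $\zeta\in\liep_\CC^*$ is a linear map $\partial_\zeta:S^2\liep_\CC\to\liep_\CC$, whose transpose multiplies linear forms by $\zeta$. So $\partial_\zeta$ is surjective for $\zeta\ne0$. By Nakayama's lemma the cokernel of $\gr\partial$ is supported at $0$. Its quotient $\gr(\operatorname{coker}\partial)$ is therefore finite dimensional.

Let $N_0\subset\gr N$ be the $S(\liep_\CC)$-module generated by the symbols of the elements \eqref{rel}. Since $\gr(\ker\partial)\subset\ker(\gr\partial)$, the module $\gr(\ker\partial/N)$ is a subquotient of $\ker(\gr\partial)/N_0$. Let $\zeta\notin Z$. After localizing at $\zeta$, the map $\gr\partial$ is a surjection of free modules, so its kernel is a direct summand with fiber $\ker\partial_\zeta$. The symbol of \eqref{rel} at $\zeta$ is $(\zeta(\eta)\xi-\zeta(\xi)\eta)^2$. By Lemma \ref{symbol}, every linear form on $S^2\liep_\CC$ which kills these vectors is in the image of the transpose of $\partial_\zeta$. Hence they span $\ker\partial_\zeta$. By Nakayama's lemma, $\zeta$ is not in the support of $\ker(\gr\partial)/N_0$.
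\end{proof}

\begin{thm}\label{DE}
Let $\pi=\chi\otimes\pi_1\otimes\dots\otimes\pi_s$ be an irreducible unitary representation of $G$. If there is a nonzero form $F$ of type $\pi$ with $DF=0$ and $EF=0$, then $\chi$ is trivial and $r(\pi)\le1$.
\end{thm}

\begin{proof}
Suppose that $\chi$ is nontrivial or that $r(\pi)\ge2$. We shall find a linear map $f$ from $\liep$ to the smooth vectors such that
\begin{equation}\label{potential}
F(x,x)=xf(x),\qquad x\in\liep .
\end{equation}
This is enough. Indeed, $F$ is symmetric and $\liep$ acts by skew symmetric operators, so \eqref{potential} gives
$$\sum_{a,b}\|F(e_a,e_b)\|^2=\sum_{a,b}\langle F(e_a,e_b),e_af(e_b)\rangle=-\sum_b\langle(EF)(e_b),f(e_b)\rangle=0 .$$

If $\chi$ is nontrivial, some $\xi\in\liep_0$ acts by a scalar $c\ne0$. This $\xi$ commutes with every $x\in\liep$, and the equation $(DF)(\xi,x)=0$ is \eqref{potential} with
$$f(x)=2c^{-1}F(\xi,x)-c^{-2}xF(\xi,\xi).$$

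Now let $r(\pi)\ge2$. The form $F$ defines a $(\lieg,K)$-map $\widehat F:P(S^2\liep_\CC)\to V_K$, which vanishes on $N$ because $DF=0$. By Subsection \ref{AV}, the variety $\AV(V_K)$ contains a point whose $j$-th component is nonzero whenever $\pi_j$ is nontrivial. There are at least two such indices $j$, or else one with $\rank X_j\ge2$. So this point is not in $Z$, and by Proposition \ref{homology} the module $V_K$ is not a quotient of $\ker\partial/N$. Since $V_K$ is irreducible, we obtain $\widehat F(\ker\partial)=0$.

Thus $\widehat F$ factors through the image of $\partial$. The obstruction to extending it from this image to $P(\liep_\CC)$ lies in $\Ext^1_{(\lieg,K)}(\operatorname{coker}\partial,V_K)$, which is zero by Propositions \ref{vanishing} and \ref{homology}. If $\widehat f$ is an extension, then $f(x)=\widehat f(1\otimes x)$ satisfies \eqref{potential}.
\end{proof}

\section{From $F$ to $h$}\label{Ftoh}

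The representations allowed by Theorem \ref{DE} are trivial or come from a single factor of rank one. For these we go back to the closed geodesics.

\begin{thm}\label{xray}
On a closed locally symmetric space $(M,g_0)$ of nonpositive curvature, a smooth symmetric $2$-tensor has zero energy if and only if it is a Lie derivative of $g_0$.
\end{thm}

\begin{proof}
We have to show that a divergence free tensor $h$ of zero energy vanishes. We may lift it to the cover $\Gamma\backslash X$ of Lemma \ref{cover}. Its form $F$ satisfies $EF=0$ and, by Proposition \ref{flat}, $DF=0$. So does the projection of $F$ to any closed invariant subspace of $L^2(\Gamma\backslash G)$. By Theorem \ref{DE},
$$F=F^0+\sum_{j\ge1,\ \rank X_j=1}F^j .$$
Here the values of $F^0$ are constants. Those of $F^j$ are smooth functions of mean zero, invariant under the normal subgroup $\prod_{i\ne j}G_i$ of $G$. They are therefore functions on $\Gamma_j\backslash G_j$, and $F^j=0$ if $\Gamma_j$ is dense. Let $I$ be the set of the remaining indices in the sum. For $j\in I$, the manifold $M_j=\Gamma_j\backslash X_j$ is closed and negatively curved.

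If $\xi\in\liep_j$ and $\eta\perp\liep_j$, the equation $(DF^j)(\xi,\eta)=0$ reads $\xi^2F^j(\eta,\eta)=0$. By skew symmetry $\xi F^j(\eta,\eta)=0$. As $\liep_j$ generates the Lie algebra of $G_j$, the function $F^j(\eta,\eta)$ is constant, hence zero. Moreover, $F^j(\liep_j,\liep_i)=0$ for $i\ne0,j$, because $K\cap G_i$ fixes no nonzero linear form on $\liep_i$. Let $y_1,\dots,y_\ell$ be Euclidean coordinates on $X_0$ and let $g^{(j)}$ be the metric of $X_j$. We obtain
$$h=h'+\sum_{j\in I}\Big(C_j+2\sum_{a=1}^\ell B_{ja}\,dy_a\Big),\qquad h'=q_0+\sum_{j\ge1,\ j\notin I}c_j\,g^{(j)}.$$
In this formula $q_0$ is a constant tensor on $X_0$, the $c_j$ are constants, $C_j$ is a symmetric $2$-tensor on $M_j$, and the $B_{ja}$ are $1$-forms on $M_j$.

Fix $j\in I$ and a closed geodesic of $M_j$. By Lemma \ref{cover} iii), some iterate of it lifts to a segment $c:[0,1]\to X_j$ of an axis of $\gamma_j\in\Gamma_j$, with $c(1)=\gamma_jc(0)$, such that $(y,\gamma_j)\in\Gamma\cap(G_0\times G_j)$ for all $y$ in a coset of $L$. Consider the curve with components $ty$ in $X_0$ and $c(t)$ in $X_j$, and constant in the other factors. It projects to a closed geodesic of $\Gamma\backslash X$. Hence
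$$q_0(y,y)+2\sum_ay_a\int_0^1B_{ja}(\dot c)\,dt+\int_0^1C_j(\dot c,\dot c)\,dt=0 .$$
A polynomial which vanishes on a coset of a lattice is zero. Thus $C_j$ and the $B_{ja}$ have zero energy on $M_j$.

By Theorem \ref{CS}, $C_j$ is a Lie derivative and $B_{ja}=d\phi_{ja}$. The tensor $2\,d\phi_{ja}\,dy_a$ is the Lie derivative of $g_0$ along $\phi_{ja}\,\partial/\partial y_a$. So $h-h'$ is a Lie derivative. Then the $G$-invariant tensor $h'$ has zero energy, and $h'=0$ by Proposition \ref{flat}. Therefore $h$ is both a Lie derivative and divergence free, and so $h=0$.
\end{proof}

\section{The tensor $h$ associated to an isospectral sequence}\label{sequence}

In this section we suppose that $(g_m)_{m\ge1}$ is a sequence of metrics on $M$, isospectral to $g_0$ but not isometric to it, which converges to $g_0$ in $C^\infty$. We discard finitely many terms whenever it is convenient. Norms and divergences refer to $g_0$.

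\subsection{The heat invariants}
\

The heat trace of a metric $g$ has the expansion $(4\pi t)^{-n/2}\sum_kA_k(g)t^k$, where $A_k(g)$ is the integral of a universal curvature polynomial depending on the $2k$-jet of $g$. We use Gilkey's theorem on the leading terms \cite{Gi, BGO}: for $k\ge3$,
\begin{equation}\label{gilkey}
(-1)^kA_k(g)=\int_M\big(\alpha_k|\nabla^{k-2}\scal|^2+\beta_k|\nabla^{k-2}\Ric|^2+Q_k\big)\,dv_g .
\end{equation}
Here everything refers to $g$, the constants $\alpha_k$ and $\beta_k$ are positive, and $Q_k$ is a universal polynomial in the curvature and its covariant derivatives of order at most $k-3$.

\begin{prop}\label{compact}
After pulling back each $g_m$ by a diffeomorphism, the tensors $h_m=g_m-g_0$ are divergence free, the numbers $\eps_m=\|h_m\|_{L^2}$ are positive and tend to zero, and the sequence $h_m/\eps_m$ is bounded in $C^\infty$.
\end{prop}

\begin{proof}
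The normalization $\dv h_m=0$, with $h_m\to0$ in $C^\infty$, is the usual slice construction \cite{Ebin}, which we recall. We solve $\dv\big((\exp Y)^*g_m\big)=0$ for a vector field $Y$ orthogonal to the Killing fields. The left hand side is also orthogonal to them. Its linearization $Y\mapsto\dv\mathcal L_Yg_0$ is elliptic and selfadjoint, and its kernel consists of the Killing fields. So the implicit function theorem gives locally unique solutions $Y_m\to0$ in each H\"older space, and these are smooth by elliptic regularity. We have $\eps_m>0$ because $g_m$ is not isometric to $g_0$.

The differential of $A_j$ at $g_0$ is $h\mapsto\int\langle S_j,h\rangle$, where the tensor $S_j$ is a universal expression in the curvature of $g_0$ and its covariant derivatives. Hence $S_j$ is parallel. The parallel tensors form a finite dimensional space, so all the $S_j$ lie in the span of $S_0,\dots,S_{k_0}$ for some $k_0$. Let $k>2k_0+2$, and choose constants $b_j$ such that $g_0$ is a critical point of the spectral invariant $(-1)^kA_k-\sum_{j\le k_0}b_jA_j$. By \eqref{gilkey} this invariant is
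$$\int_M\big(\alpha_k|\nabla^{k-2}\scal|^2+\beta_k|\nabla^{k-2}\Ric|^2\big)\,dv_g+B(g),$$
where $B(g)$ is the integral of a smooth function of the $(k-1)$-jet of $g$. The first term vanishes at $g_0$ together with its differential, so $g_0$ is a critical point of $B$. By isospectrality and Taylor's formula,
$$\|\nabla_{g_m}^{k-2}\Ric_{g_m}\|_{L^2}^2\le C\big(B(g_0)-B(g_m)\big)\le C'\|h_m\|_{H^{k-1}}^2 .$$
Let $\Ric'$ be the linearization of the Ricci tensor at $g_0$. Since $\nabla\Ric_{g_0}=0$, Taylor's formula also gives
$$\|\nabla_{g_m}^{k-2}\Ric_{g_m}-\nabla^{k-2}\Ric'(h_m)\|_{L^2}\le C\|h_m\|_{H^{k-1}}+C\|h_m\|_{C^k}\|h_m\|_{H^k}.$$

If $\zeta\neq0$ is a real covector and $h(\zeta,\cdot)=0$, the symbol of $\Ric'$ sends $h$ to $\frac12(|\zeta|^2h+(\tr h)\,\zeta\otimes\zeta)$, which is zero only for $h=0$. Thus the operator $(\nabla^{k-2}\Ric',\nabla^{k-1}\dv)$, of order $k$, has injective symbol. The elliptic estimate now gives
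$$\|h_m\|_{H^k}\le C\|h_m\|_{H^{k-1}}+C\|h_m\|_{C^k}\|h_m\|_{H^k}.$$
For large $m$ the last term can be absorbed, and by interpolation $\|h_m\|_{H^k}\le C_k\eps_m$. Since $k$ is arbitrarily large, the proof is complete.
\end{proof}

From now on we assume this normalization.

\subsection{The wave trace}
\

Let $T>0$ be the length of a closed geodesic of $g_0$, not necessarily primitive. These lengths form a discrete set. We choose $\rho\in C_c^\infty\big((0,T+1)\big)$, equal to $1$ near $T$, whose support contains no other length. If $\lambda_j(g)$ are the eigenvalues of $g$, we put
$$\Theta_g(\tau)=\sum_j\int\rho(t)\,e^{i\tau t}\cos\Big(t\sqrt{\lambda_j(g)}\Big)\,dt .$$

We need the trace formula in a form which is uniform in the metric. Its proof is given in the Appendix.

\begin{prop}\label{trace}
There are finitely many closed manifolds $Y_\gamma$, of dimensions $1\le d_\gamma\le n$, whose points $p$ parameterize the closed unit speed geodesics $c_p:[0,T]\to(M,g_0)$, and such that, uniformly in $m$ and $\tau\ge1$,
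\begin{equation}\label{expansion}
e^{-i\tau T}\Theta_{g_m}(\tau)=\sum_\gamma\sum_{j=0}^n\tau^{\frac{d_\gamma-1}2-j}\int_{Y_\gamma}w_{\gamma,j,m}\,e^{i\tau\psi_{\gamma,m}}\,dp+O(\tau^{-1}).
\end{equation}
The functions $w_{\gamma,j,m}$ and $\psi_{\gamma,m}$ on $Y_\gamma$ do not depend on $\tau$, and they satisfy:
\begin{enumerate}
\item[i)] The $w_{\gamma,j,m}$ are uniformly bounded, and $w_{\gamma,0,m}=\kappa_{d_\gamma}w_\gamma+O(\eps_m)$. Here $w_\gamma$ is a positive continuous function, and $\kappa_d\ne0$ depends only on $d$ and $n$.
\item[ii)] The $\psi_{\gamma,m}$ are real, $\|\psi_{\gamma,m}\|_{C^1}=O(\eps_m)$, and
$$\psi_{\gamma,m}(p)=\frac12\int_0^Th_m(\dot c_p,\dot c_p)\,dt+O(\eps_m^2).$$
\end{enumerate}
An expansion \eqref{expansion} also holds for $g_0$, with $\psi_{\gamma,0}=0$.
\end{prop}

\subsection{Separation of the families}
\

The families of the largest dimension dominate \eqref{expansion}, and they all come with the same constant $\kappa_d$. To reach the other families we use the fact that a sum of powers of $\tau$ which is bounded on a very long interval is almost constant in the middle of it.

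\begin{prop}\label{separate}
There exists $\delta>0$ such that $\|\psi_{\gamma,m}\|_\infty=O(\eps_m^{1+\delta})$ for all $\gamma$.
\end{prop}

\begin{proof}
We omit the index $m$ and use descending induction on $d$, starting with $d=n$. Assume that $\|\psi_\gamma\|_\infty=O(\eps^{1+4\delta})$ whenever $d_\gamma>d$, for some $0<\delta<1/8$. We must prove an estimate of the same kind when $d_\gamma=d$. Let
$$\Psi(\tau)=\sum_{d_\gamma=d}\int_{Y_\gamma}w_\gamma\,e^{i\tau\psi_\gamma}\,dp,\qquad J=[\eps^{-1+2\delta},\eps^{-1-2\delta}].$$

If $\tau\in J$ and $d_\gamma>d$, then $\tau\psi_\gamma=O(\eps^{2\delta})$ and $\tau\le\eps^{-2}$. So in these terms of \eqref{expansion} we may replace $e^{i\tau\psi_\gamma}$ by its Taylor polynomial of a fixed large degree, with a total error $O(\tau^{-1})$. They become linear combinations of powers of $\tau^{1/2}$, and so is the expansion for $g_0$. The terms with $d_\gamma<d$, and those with $d_\gamma=d$ and $j\ge1$, are $O(\tau^{(d-2)/2})$. We divide the identity $e^{-i\tau T}\Theta_{g_m}=e^{-i\tau T}\Theta_{g_0}$ by $\kappa_d\tau^{(d-1)/2}$. Since $\tau^{-1/2}\le\eps^{1/4}$ on $J$, we obtain
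\begin{equation}\label{powers}
\Psi(\tau)=\sum_{|k|\le k_1}a_k\,\tau^{k/2}+O(\eps^{1/4}),\qquad\tau\in J.
\end{equation}
The integer $k_1$ is fixed, and the coefficients $a_k$ depend on $m$ but not on $\tau$.

The function $\Psi$ is uniformly bounded, hence so is the sum in \eqref{powers} on $J$. The functions $t^{k/2}$ are linearly independent on $[1,2]$. Therefore $|a_k|\tau_0^{k/2}\le C$ whenever $[\tau_0,2\tau_0]\subset J$. We take $\tau_0=\frac12\eps^{-1-2\delta}$ if $k>0$, and $\tau_0=\eps^{-1+2\delta}$ if $k<0$. It follows that
$$\Psi(\tau)=a_0+O(\eps^{\delta/2})\qquad\text{for }\ \eps^{-1+\delta}\le\tau\le\eps^{-1-\delta}.$$

As $\psi_\gamma=O(\eps)$, we have $\Psi(\eps^{-1+\delta})=\Psi(0)+O(\eps^\delta)$. Thus $a_0=\Psi(0)+O(\eps^{\delta/2})$. Now we take $\tau=c/\eps$, with $c>0$ so small that $|\tau\psi_\gamma|\le1$. Taking real parts we get
$$\sum_{d_\gamma=d}\int_{Y_\gamma}w_\gamma\,\big(1-\cos(c\,\psi_\gamma/\eps)\big)\,dp=O(\eps^{\delta/2}).$$
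Since $w_\gamma>0$, this gives $\|\psi_\gamma/\eps\|_{L^2}^2=O(\eps^{\delta/2})$ for $d_\gamma=d$. On a closed manifold of dimension $d$, the functions $v$ in a bounded subset of $C^1$ satisfy $\|v\|_\infty^{d+2}\le C\|v\|_{L^2}^2$. Hence $\|\psi_\gamma/\eps\|_\infty=O(\eps^{\delta/(2d+4)})$, and the induction continues with a smaller $\delta$.
\end{proof}

\begin{cor}\label{limit}
A subsequence of $h_m/\eps_m$ converges in $C^\infty$ to a divergence free tensor $h$ of zero energy with $\|h\|_{L^2}=1$.
\end{cor}

\begin{proof}
By Proposition \ref{compact} a subsequence converges, and its limit $h$ is divergence free of norm one. Given a closed geodesic, let $T$ be its length. We divide the formula in Proposition \ref{trace} ii) by $\eps_m$ and apply Proposition \ref{separate}. In the limit, the integral of $h$ over this geodesic is zero.
\end{proof}

\section{Spectral isolation}\label{isolation}

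We have now all the ingredients of our main result.

\begin{thm}\label{main}
Let $(M,g_0)$ be a closed connected locally symmetric space of nonpositive sectional curvature. Then $g_0$ has a $C^\infty$ neighborhood in which every Riemannian metric isospectral to $g_0$ is isometric to $g_0$.
\end{thm}

\begin{proof}
A circle is determined by its length, so let $n\ge2$. If the statement were false there would be a sequence $(g_m)$ as in Section \ref{sequence}. By Theorem \ref{xray}, the tensor $h$ of Corollary \ref{limit} would be a Lie derivative. Being divergence free it would vanish, although its norm is one.
\end{proof}

\begin{cor}
Let $g_t$, $0\le t\le1$, be a path of isospectral metrics on $M$ starting at $g_0$, continuous in the $C^\infty$ topology. Then every $g_t$ is isometric to $g_0$.
\end{cor}

\begin{proof}
The set of $t$ for which $g_t$ is isometric to $g_0$ is open, by Theorem \ref{main} applied to $g_t$. It is closed by the theorems of Arzel\`a--Ascoli and Myers--Steenrod.
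\end{proof}

The topology can be weakened by means of a theorem of Zhou \cite{Zh}: a family of isospectral metrics on a closed manifold, with uniformly bounded sectional curvatures, is precompact in $C^\infty$ modulo diffeomorphisms.

\begin{cor}
For each $b>0$, the metric $g_0$ has a $C^0$ neighborhood in which every metric isospectral to $g_0$, with sectional curvatures in $[-b,b]$, is isometric to $g_0$. In particular, Theorem \ref{main} holds for a $C^2$ neighborhood.
\end{cor}

\begin{proof}
Take a sequence of counterexamples converging to $g_0$ in $C^0$. By Zhou's theorem, a subsequence converges in $C^\infty$, after pulling back, to a metric $g_\infty$. Both $g_0$ and $g_\infty$ are Gromov--Hausdorff limits of this subsequence, so they are isometric. This contradicts Theorem \ref{main} for $g_\infty$.
\end{proof}

\begin{remark}
Let us compare with the known cases. For $X=X_0$, Theorem \ref{main} is the theorem of \cite{Ku}. For $X=X_1$ of rank one, the situation of \cite{Sh}, every $Y_\gamma$ is a circle, the equation $DF=0$ is empty, and Theorem \ref{xray} reduces to Theorem \ref{CS}. The word ``neighborhood'' cannot simply be replaced by ``all closed manifolds'', in view of \cite{Vi, Sp}.

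We make no claim when $X$ has a factor of compact type. In that case conjugate points give different phases to families of the same dimension, and $G$ has nontrivial unitary representations of finite dimension. So the proofs of Proposition \ref{separate} and Theorem \ref{DE} do not apply.
\end{remark}

\section{Appendix}

Here we prove Proposition \ref{trace}. In this section $\Gamma$ is the full fundamental group of $M$, and $d_g$ is the distance of the lift to $X$ of a metric $g$.

For $e\ne\gamma\in\Gamma$, the function $f_\gamma(p)=d_{g_0}(p,\gamma p)$ is positive, analytic and convex. Its critical points are its minima, and they form the union $\mathrm{Min}(\gamma)$ of the axes of $\gamma$ (see \S6 in \cite{BGS}). The following lemma is well known, compare \cite{DKV}.

\begin{lem}\label{bott}
The set $\mathrm{Min}(\gamma)$ is a submanifold, and the Hessian of $f_\gamma$ is positive definite on its normal spaces.
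\end{lem}

\begin{proof}
The set is closed and convex, and by analyticity it contains the whole geodesic through any two of its points. So it is a totally geodesic submanifold.

Let $c:[0,T]\to X$ be the unit speed segment from $p\in\mathrm{Min}(\gamma)$ to $\gamma p$. Given $v\in T_pX$, let $J$ be the Jacobi field along $c$ with $J(0)=v$ and $J(T)=\gamma_*v$. Its tangential component is constant, because $\gamma_*\dot c(0)=\dot c(T)$. By the second variation formula, the Hessian at $v$ is
$$\int_0^T\big(|J'|^2-\langle R(J,\dot c)\dot c,J\rangle\big)\,dt\ \ge0 .$$
If it vanishes, then $J$ is parallel and $\langle R(v,\dot c)\dot c,v\rangle=0$. In a symmetric space this implies that $v$ and $\dot c(0)$ are tangent to a flat. In this flat the lines $\exp(tv)$ and $\gamma\exp(tv)=\exp(tJ(T))$ are parallel. Hence $f_\gamma(\exp tv)=T$ for all $t$, and $v$ is tangent to $\mathrm{Min}(\gamma)$.
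\end{proof}

\begin{proof}[Proof of Proposition \ref{trace}]
Let $g$ be $g_0$, or $g_m$ with $m$ large. The exponential maps of $(X,g_0)$ are diffeomorphisms and $M$ is compact, so the injectivity radius of $(X,g)$ exceeds $T+2$. We may therefore use the Hadamard parametrix for $\cos(t\sqrt{\Delta_g})$ on $X$ when $|t|\le T+1$ (see \cite{Be}, and \S17.4 in \cite{Ho}). It shows that the kernel of $\int\rho(t)e^{i\tau t}\cos(t\sqrt{\Delta_g})\,dt$ vanishes for $d_g(p,q)>T+1$ and is of the form
\begin{equation}\label{hadamard}
\mathcal K_\tau(p,q)=e^{i\tau d_g(p,q)}\sum_{j=0}^n\tau^{\frac{n-1}2-j}\,a_j(g;p,q)+O(\tau^{-1}).
\end{equation}
The $a_j$ are smooth and are supported where $d_g\in\operatorname{supp}\rho$. Moreover,
$$a_0=\kappa\,\rho(d_g)\,d_g^{-(n-1)/2}\,\mathcal J_g^{-1/2},$$
where $\mathcal J_g>0$ is the Jacobian of the exponential map and $\kappa\ne0$ depends only on $n$. The coefficients of the parametrix solve transport equations along the geodesics, and its remainder is controlled by the energy inequality. Both involve only finitely many derivatives of $g$. Hence \eqref{hadamard} is uniform in $m$. By Proposition \ref{compact}, on the supports of the $a_j$ the functions $d_{g_m}$ and $a_j(g_m)$ differ from those of $g_0$ by $O(\eps_m)$ in every $C^k$ norm.

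The corresponding kernel on $M$ is $\sum_{\gamma\in\Gamma}\mathcal K_\tau(p,\gamma q)$. We take its trace and group the terms by conjugacy classes. If $\Gamma_\gamma$ is the centralizer of $\gamma$, we get
$$\Theta_g(\tau)=\sum_{[\gamma]}\int_{\Gamma_\gamma\backslash X}\mathcal K_\tau(p,\gamma p)\,dv_g(p).$$
The set of pairs $(p,\gamma)$ with $d_{g_0}(p,\gamma p)\le T+2$ is compact modulo $\Gamma$. So only finitely many classes contribute, each one over a fixed compact set. The identity contributes $O(\tau^{-1})$, since $0\notin\operatorname{supp}\rho$.

For each class with $\min f_\gamma=T$ we put $Y_\gamma=\Gamma_\gamma\backslash\mathrm{Min}(\gamma)$. This is a closed manifold. A point $p\in Y_\gamma$ gives the closed geodesic $c_p$, which is the projection of the segment from $p$ to $\gamma p$, and every closed geodesic of length $T$ arises in this way. By the choice of $\rho$, the $Y_\gamma$ contain all the critical points of the functions $f_\gamma$ with value in $\operatorname{supp}\rho$. Hence, outside small tubular neighborhoods of the $Y_\gamma$, the gradients of the phases $f_{\gamma,m}(p)=d_{g_m}(p,\gamma p)$ are bounded away from zero on the supports of the amplitudes. Integration by parts shows that this region contributes $O(\tau^{-1})$.

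By Lemma \ref{bott} and the implicit function theorem, $f_{\gamma,m}$ has exactly one critical point on the normal disc at $p\in Y_\gamma$. It is a nondegenerate minimum, at distance $O(\eps_m)$ from $p$. Let $T+\psi_{\gamma,m}(p)$ be the critical value. Then $\|\psi_{\gamma,m}\|_{C^1}=O(\eps_m)$ and
$$\psi_{\gamma,m}(p)=f_{\gamma,m}(p)-T+O(\eps_m^2).$$
The first variation of the distance with respect to the metric now gives ii).

Finally we apply the stationary phase formula with parameters (\S7.7 in \cite{Ho}) on the normal discs, which have dimension $n-d_\gamma$. The phases are bounded in $C^\infty$ and uniformly nondegenerate, so we obtain \eqref{expansion} with bounded coefficients and a uniform remainder. As the normal Hessian is positive definite, its signature is $n-d_\gamma$. Thus i) holds with
$$\kappa_d=\kappa\,(2\pi)^{\frac{n-d}2}e^{\frac{i\pi(n-d)}4},\qquad w_\gamma(p)=T^{-\frac{n-1}2}\big(\mathcal J_{g_0}(p,\gamma p)\,\det\operatorname{Hess}^\perp_pf_\gamma\big)^{-1/2}.$$
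For $g=g_0$ the critical values are all equal to $T$, so $\psi_{\gamma,0}=0$.
\end{proof}

\end{document}
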